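\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Pach}{\mathbf{Pach}}
\newcommand{\PL}{\mathbf{PL}}
\newcommand{\Man}{\mathbf{Man}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Movie moves for triangulated 4-manifolds from convex polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
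We find a complete set of relations among Pachner moves in dimension at most four. In dimension four, commutation and eight heptagons present the groupoid of closed smooth manifolds and smooth isotopy classes of diffeomorphisms.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Reidemeister moves suffice to define an invariant of links. To make it functorial, one must also know when two sequences of moves describe the same thing. For links this is answered by the movie moves of Carter and Saito~\cite{CS}. Queffelec and Walker~\cite{QW} treat framed webs and foams, by listing the singularities that occur in generic families.

For manifolds, the role of Reidemeister's theorem is played by Pachner's~\cite{Pa}: two triangulations of a closed PL manifold are joined by a sequence of local moves. Such a sequence can be read as a movie of a homeomorphism. In this paper we determine the corresponding movie moves, in dimensions $2$, $3$ and $4$.

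\subsection{Relations among Pachner moves}

A triangulated surface is dual to a trivalent web, and a triangulated $3$-manifold to a foam. The moves of~\cite{QW} change the position of a fixed foam. Pachner moves change the foam itself, and they underlie state sums such as that of Turaev and Viro~\cite{TV}. A theory that assigns vector spaces to $n$-manifolds and maps to Pachner moves gives representations of mapping class groups only if it respects the relations among the moves.

For ideal triangulations of surfaces, these relations are generated by commutation and the pentagon, by work of Harer~\cite{Har} and Penner~\cite{Pe}. In dimension $n$ there are natural candidates, the $(n+3)$-gons formed by the triangulations of $n+3$ points in $\R^n$. They are secondary polytopes~\cite{GKZ}. They have been studied as algebraic equations, for example in~\cite{DM,Ko}, and they define the groups of Fedoseev, Manturov and Nikonov~\cite{FMN}. To our knowledge, whether they generate all relations was not known for $n=3$ or $n=4$.

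\subsection{From PL homeomorphisms to diffeomorphisms}

The closest earlier result we know of is Mn\"ev's combinatorial model for the classifying space of the PL homeomorphism group~\cite{Mn}. It allows arbitrary subdivisions of balls, so it does not give a finite list of local relations.

With a finite list, the Alexander trick is no longer built in, and this changes the answer. We prove that the polygons, together with commutation, present the \emph{smooth} mapping class group. In dimension $3$ the smooth and PL groups agree. In dimension $4$ we obtain a combinatorial presentation of $\pi_0\Diff(M)$ for every closed smooth $M$. This includes $\pi_0\Diff(S^4)$, although PL isotopy sees only the orientation there.

\subsection{Generic families}

As in~\cite{QW}, generators come from degeneracies of codimension one and relations from those of codimension two. Our parameters are finite configurations of points, so no jet spaces are needed. Factoring subdivisions by varying heights goes back to~\cite{GKZ,Mo,Wl}, and Kaloghiros obtained relations in a similar way in birational geometry~\cite{Ka}. The factors are not Pachner moves but flips with arbitrary links, the stellar exchanges of~\cite{Li}. Our main combinatorial task is to decompose these coherently.

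The comparison with diffeomorphisms follows the approach to smoothing of Cairns and Kuiper~\cite{Ca,Ku}, through spaces of linear realizations of a sphere. We carry it out in families, using the theorems of Smale~\cite{Sm} and Hatcher~\cite{Hat}.

\subsection{Results}

Section~\ref{sec:reg} recalls regular subdivisions and lists the polygons.

Section~\ref{sec:moves} defines the groupoid $\Pach_n$ by generators and relations. Theorem~\ref{th:PL} identifies it with PL homeomorphisms modulo simplexwise linear isotopies.

Section~\ref{sec:smooth} compares this quotient with diffeomorphisms. The main result is Theorem~\ref{th:main}: for $n\le4$, the groupoid $\Pach_n$ is equivalent to that of closed connected smooth $n$-manifolds and isotopy classes of diffeomorphisms.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Regular subdivisions}\label{sec:reg}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

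Throughout, $n\in\{2,3,4\}$. A \emph{triangulation} is a finite connected simplicial complex whose vertex links are PL $(n-1)$-spheres. We identify a simplex with its set of vertices, write $\partial A$ for the complex of proper subsets of $A$, and call maximal simplices \emph{facets}. Subdivisions are always linear. Our reference for this section is~\cite{DRS}.

Let $K$ be a triangulation and $\A\subset|K|$ a finite set containing the vertices. A \emph{height} is an element $\omega\in\R^\A$. A \emph{cell} of $\omega$ is a set
\[
\{a\in\A\cap\Delta \mid \ell(a)=\omega(a)\},
\]
where $\Delta$ is a closed simplex of $K$ and $\ell$ is an affine function with $\ell\le\omega$ on $\A\cap\Delta$. We write $K(\omega)$ for the set of cells. Their convex hulls subdivide $K$. If all cells are affinely independent, $K(\omega)$ is a triangulation, which we call \emph{regular over $K$}. Points of $\A$ lying in no cell are \emph{unused}.

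A \emph{circuit} is a minimal affinely dependent subset $D\subset\A$ contained in a simplex. The signs of its dependence $\lambda_D\in\R^\A$ split it as $D=A\sqcup B$. The simplices $\conv A$ and $\conv B$ meet in one point, interior to both, the \emph{Radon point}. The smallest simplex of $K$ containing $D$ is its \emph{carrier}. It has dimension at least one, and it is also the carrier of $A$ and of $B$.

We call $D$ \emph{critical} at $\omega$ if it lies in a cell. This forces $\lambda_D\cdot\omega=0$. The \emph{rank} of $\omega$ is the dimension of the span of the critical $\lambda_D$. Heights of rank at least $r$ thus lie in finitely many subspaces of codimension $r$. We use three standard facts.

\begin{enumerate}
\item[(S1)] For small $\eta$, $K(\omega+\eta)$ is obtained by subdividing each cell of $\omega$ according to $\eta$. In particular it depends only on the numbers $\lambda_D\cdot\eta$ with $D$ critical at $\omega$.
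\item[(S2)] If $D=A\sqcup B$ is critical, a cell containing $A$ or $B$ contains $D$. Indeed $\lambda_D\cdot(\omega-\ell)=0$ and $\omega-\ell\ge0$.
\item[(S3)] In rank one there is a single critical circuit $D$. The cells containing it are the sets $D\sqcup\sigma$, for $\sigma$ in a simplicial sphere $L$. Crossing the hyperplane $\lambda_D\cdot\omega=0$ exchanges $A*\partial B*L$ and $\partial A*B*L$.
\end{enumerate}

A path of heights is \emph{generic} if it has rank zero except at finitely many such crossings.

\begin{lemma}\label{lem:cofinal}
If $W$ is regular over $K_1$ and $K_1$ is regular over $K$, then $W$ is regular over $K$. Finitely many PL triangulations of one manifold have a common subdivision that is regular over each of them.
\end{lemma}

\begin{proof}
Let $\A$ be the vertex set of $W$. Extend a height defining $K_1$ linearly over the simplices of $K_1$, to a function $f$. By (S1),
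\begin{equation}\label{eq:refine}
K(Cf+\omega)=K_1(\omega)
\end{equation}
for $\omega$ in a bounded set and $C$ large. This proves the first claim.

For the second, start from any common subdivision $W_0$. By the first claim and induction, it suffices to find a subdivision regular over both $W_0$ and one given $K$. Embed $K$ linearly in a Euclidean space. Choose affine functions $\ell_j$ such that every simplex of $W_0$ is defined by some of the inequalities $\pm\ell_j\ge0$. Let $\A$ be the vertex set of the polyhedral complex they cut out on $K$, and put $f=\sum|\ell_j|$. Then $K(f)=W_0(f)$ is this complex, and $K(f+\eta)=W_0(f+\eta)$ is a triangulation for small generic $\eta$.
\end{proof}

The same definitions apply to a finite subset of $\R^n$. Let $V$ consist of $n+3$ points in general position. Heights modulo affine functions form a plane. The indicator functions $e_v$ of the points span $n+3$ rays, which cut this plane into $n+3$ sectors. Each sector gives a triangulation of $\conv V$, in which $V\setminus\{v,w\}$ is a facet exactly when the sector lies in the cone spanned by $e_v$ and $e_w$. These triangulations all have the same boundary. On the ray of $e_v$ the circuit $V\setminus\{v\}$ is critical. We call this cycle of triangulations the \emph{polygon} of $V$.

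The opposite rays separate the $e_v$ into an odd number of blocks, at least three. The sizes of the blocks, up to rotation and reflection, determine the polygon. To recover it, place the blocks near the vertices of a regular polygon centered at the origin and apply the rule above. The complete list is:
\[
\begin{array}{ll}
n=2: & 311,\ 221,\ 11111;\\
n=3: & 411,\ 321,\ 222,\ 21111;\\
n=4: & 511,\ 421,\ 331,\ 322,\ 31111,\ 22111,\ 21211,\ 1111111.
\end{array}
\]
For example, the hexagon $21111$ equates two sequences of three $2$--$3$ moves.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Movie moves for triangulations}\label{sec:moves}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Moves and relations}

Let $T$ be a triangulation and $A,B$ disjoint nonempty sets, with $D=A\cup B$ of cardinality at least three. Suppose that $A\in T$, $B\notin T$ and $\lk(A)=\partial B*L$. The \emph{flip} $(A,B,L)$ replaces $A*\partial B*L$ by $\partial A*B*L$. The sphere $L$ has dimension $n+1-|D|\le2$. When $B$ is a single new vertex, this is the stellar subdivision at $A$.

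A \emph{Pachner move}, or just a \emph{move}, is a flip with $|D|=n+2$, so that $L=\{\emptyset\}$. It changes the set of facets by symmetric difference with the set of $(n+1)$-element subsets of $D$. It is therefore determined by $T$ and its \emph{vertex set} $D$. Whether the move $(A,B)$ can be performed depends only on the facets containing $A$ or $B$.

\begin{definition}\label{def:pach}
The groupoid $\Pach_n$ has triangulations as objects. It is generated by Pachner moves and simplicial isomorphisms, subject to the following relations.
\begin{enumerate}
\item[(R0)] Isomorphisms compose as usual, and a move is inverse to the reverse move. If $m\colon T\to T'$ is a move and $g$ is an injective relabeling of the vertices of $T\cup T'$, then $g(m)\circ g=g\circ m$.
\item[(R1)] \emph{Commutation.} If two moves can be performed in either order and their vertex sets share at most $n$ elements, the two composites are equal.
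\item[(R2)] \emph{Polygons.} If $T$ contains one of the triangulations of a polygon, and the $n+3$ moves of that polygon can be performed successively in $T$, their composite is the identity.
\end{enumerate}
\end{definition}

In (R1) the two moves take place in balls with disjoint interiors. We will use it in the following form. Say that a sequence of moves is \emph{centered at} $(A,B)$ if, for each of its moves $(A',B')$, each of $A'$ and $B'$ contains $A$ or $B$.

\begin{lemma}\label{lem:indep}
Consider two sequences of moves starting at $T$, centered at $(A_1,B_1)$ and $(A_2,B_2)$. Suppose that no vertex set of the first contains $A_2$ or $B_2$, and no vertex set of the second contains $A_1$ or $B_1$. Then they can be performed in either order, and they commute.
\end{lemma}

\begin{proof}
Neither sequence changes the facets that decide whether a move of the other can be performed, so all shuffles are possible. A vertex set of one sequence misses an element of $A'$ and an element of $B'$, for each move $(A',B')$ of the other. Hence (R1) applies.
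\end{proof}

\subsection{Flips}

By Steinitz's theorem, a simplicial sphere $L$ of dimension at most two is the boundary of a convex polytope, and any two such polytopes are joined by a path of realizations, up to an affine isomorphism~\cite{RG}. Let $\Gamma\subset\R^{\dim L+2}$ be the cone over a realization, with facet inequalities $u_\sigma\ge0$. A generic segment from the interior of $-\Gamma$ to the interior of $\Gamma$ crosses each hyperplane $u_\sigma=0$ once. We call the resulting order $\sigma_1,\dots,\sigma_m$ of the facets of $L$ a \emph{line order}. These are the shellings of Bruggesser and Mani~\cite{BM}.

\begin{lemma}\label{lem:sweep}
For a flip $(A,B,L)$ and a line order, the moves with vertex sets $D\cup\sigma_1,\dots,D\cup\sigma_m$ can be performed successively. They are centered at $(A,B)$, and their result is that of the flip.
\end{lemma}

\begin{proof}
Write the $j$-th crossing point as $\sum_{w\in\sigma_j}c_ww$. Let $P_j$ and $Q_j$ be the sets where $c_w>0$ and $c_w<0$. Evaluating $u_\sigma$ at this point shows that any other facet containing $P_j$ comes after $\sigma_j$, and any other facet containing $Q_j$ comes before it.

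After $j-1$ symmetric differences, the facets containing $A$ or $B$ are:
\begin{itemize}
\item $(D\setminus a)\cup\sigma_i$, for $a\in A$ and $i<j$;
\item $(D\setminus b)\cup\sigma_i$, for $b\in B$ and $i\ge j$;
\item $D\cup\rho$, for $\rho$ a codimension one face shared by $\sigma_i$ and $\sigma_{i'}$ with $i<j\le i'$.
\end{itemize}
None contains $B\cup P_j$. Those containing $A\cup Q_j$ are the sets $(D\cup\sigma_j)\setminus x$ with $x\in B\cup P_j$. So the move $(A\cup Q_j,B\cup P_j)$ can be performed. For $j=m+1$ the list describes $\partial A*B*L$.
\end{proof}

We call such a sequence a \emph{sweep}.

\begin{lemma}\label{lem:square}
If moves with distinct vertex sets $S$ and $S'$ can be performed in either order, the two composites are equal in $\Pach_n$.
\end{lemma}

\begin{proof}
By (R1) we may assume $S=E\cup a$ and $S'=E\cup b$, with $|E|=n+1$. Of the four triangulations in the square, choose one, $T$, that does not contain $E$. In $T$ the move $S$ has the form $(A\cup a,B)$ with $E=A\sqcup B$, and $B$ is the unique minimal subset of $E$ not in $T$. So the move $S'$ in $T$ is $(A\cup b,B)$. After $S$ has been performed, the move $S'$ is $(A,B\cup b)$. It follows that $\lk_T(A)=\partial B*\partial\{a,b\}$, and the square compares the two sweeps of this flip.

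Suppose first that $\{a,b\}\notin T$. Realize $E$ as a circuit of type $(A,B)$ in a hyperplane of $\R^n$. Put $a$ and $b$ on opposite sides, on a line through a generic interior point of $\conv E$. The convex hull has boundary $\partial A*\partial B*\partial\{a,b\}$. In the plane of heights, $e_a$ and $e_b$ span the same ray, and no other two of the $e_v$ are proportional. Crossing that ray performs our flip.

Pushing one point of $E$ slightly to either side of the hyperplane separates $e_a$ from $e_b$, in the two possible orders. We get two polygons, which differ exactly by our square. Every simplex not in the boundary contains $A$, $B$ or $\{a,b\}$, and no facet of $T$ outside $\st(A)$ does. So both polygons can be performed in $T$, and the square follows from (R2).

If $\{a,b\}\in T$, subdivide this edge by a sweep, with a new vertex $z$. No facet of $T$ containing $\{a,b\}$ contains $A$ or $B$, and neither $S$ nor $S'$ contains $\{a,b\}$ or $z$. By Lemma~\ref{lem:indep}, the sweep conjugates our square to one of the kind just treated.
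\end{proof}

\begin{lemma}\label{lem:flip}
All sweeps of a flip give the same morphism of $\Pach_n$.
\end{lemma}

\begin{proof}
No three of the $u_\sigma$ are linearly dependent. Otherwise one would be a positive combination of the other two, and would not define a facet. So in a generic one-parameter family of segments, the line order changes only by exchanging consecutive terms, and Lemma~\ref{lem:square} applies. Thus the morphism depends at most on $\Gamma$. A line order persists when $\Gamma$ is perturbed, and we conclude by Steinitz's theorem.
\end{proof}

From now on a flip is a morphism of $\Pach_n$. It is compatible with relabeling, and the reverse flip is its inverse.

\subsection{Families of polytopes}

A \emph{configuration} is a finite labeled family $p$ of points affinely spanning $\R^{n+1}$. Its \emph{cells} are the sets of labels lying on a supporting hyperplane of $\conv p$. Cells of nearby configurations are contained in cells of $p$, and (S2) holds here too. We call $p$ \emph{simplicial} if all its cells are affinely independent. Its maximal cells are then the facets of a triangulated sphere $\Sigma(p)$.

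We will graft a part of this sphere into another manifold. Fix a configuration $p_0$, a set $\Sigma_0$ of maximal cells of $p_0$ having $n+1$ elements, and a set $T_0$ of $(n+1)$-element sets. Assume:
\begin{enumerate}
\item[(G)] if a subset of a maximal cell not in $\Sigma_0$ lies in a member of $T_0$, then it lies in a member of $\Sigma_0$.
\end{enumerate}
Let $\U$ be a small ball of configurations around $p_0$. For simplicial $p\in\U$, let $T(p)$ be the complex with facets $(\Sigma(p)\setminus\Sigma_0)\cup T_0$. Assume that one $T(p)$ is a triangulation.

\begin{proposition}\label{prop:local}
All the $T(p)$ are triangulations, and there are morphisms $\tau(p,p')\colon T(p)\to T(p')$, locally constant in $p$ and $p'$, such that $\tau(p',p'')\,\tau(p,p')=\tau(p,p'')$.

Suppose moreover that the cells of $p_1\in\U$ contain exactly one circuit $D$, with $|D|\ge3$, and that those containing it are $D\sqcup\sigma$ for $\sigma\in L$. Let $p_\pm$ be obtained by moving one point of $D$ slightly towards, and away from, an interior point of $\conv p_1$. Then $\tau(p_-,p_+)$ is the composite of the moves $D\cup\sigma$ in a line order.
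\end{proposition}

\begin{proof}
For each set $S$ of $n+2$ labels, affine dependence is the vanishing of a determinant. A generic path crosses these hypersurfaces one at a time, at points where $S$ is a circuit. If $S$ is not a cell there, $\Sigma(p)$ does not change. Otherwise it changes by a move $(A,B)$ with vertex set $S$. The members of $\Sigma_0$ are facets both before and after, so none contains $A$ or $B$. By (G), no member of $T_0$ does. The same move therefore applies to $T(p)$. Let $\tau$ be the composite of these moves along the path.

To show that $\tau$ depends only on the endpoints, it suffices to check small loops around each point outside a closed semialgebraic set of codimension three. The locus where $n+1$ given points are dependent is irreducible of codimension two. So is the locus where $n+3$ given points lie on a hyperplane. Discarding proper subvarieties of these, we are left with three cases.

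\emph{(i) Any $n+1$ points are independent, and no $n+3$ lie on a hyperplane.} The dependent cells are circuits with $n+2$ elements. By (S2) and Lemma~\ref{lem:indep}, their moves span a cube with commuting faces. A small loop gives a closed path in this cube.

\emph{(ii) There is a circuit $E$ with $n+1$ elements, and every dependent set of $n+2$ points contains $E$.} If $E$ lies in no cell, nothing happens. Otherwise $E$ spans a codimension two face of the polytope, and the only dependent maximal cells are the two pyramids $E\cup a$ and $E\cup b$. A small loop uses only these two vertex sets, each an even number of times. It is trivial by Lemma~\ref{lem:square}.

\emph{(iii) A set $V$ of $n+3$ points is in general position in a hyperplane, and contains every dependent set of $n+2$ points.} If $V$ is not a cell, nothing happens. Otherwise, in nearby configurations, $V$ is the graph of a height on a slightly perturbed copy of itself. A small loop gives a closed path in the polygon of $V$, which is trivial by (R2).

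No move occurs near a simplicial configuration, so $\tau$ extends to all of these and is locally constant.

For the last assertion, the tangent cone of $\conv p_1$ along $D$, modulo the affine span of $D$, is a cone $\Gamma$ over a realization of $L$. If one point of $D$ is displaced by $\delta$, then $D\cup\sigma$ is dependent exactly when $u_\sigma(\delta)=0$. The displacements giving $p_\pm$ project to the interiors of $\pm\Gamma$. A generic perturbation of the segment between them produces the stated moves.
\end{proof}

\subsection{Families of heights}\label{sec:heights}

We return to $K$ and $\A$. By (S3), a generic path of heights gives a composite of flips.

\subsubsection{Local model near a simplex}

Let $F$ be a simplex of $K$ of dimension at least one. Its link has dimension at most two. By Steinitz's theorem and a free sum with a simplex, there is a polytope $Q\subset\R^{n+1}$, with the origin in its interior, whose boundary is $\partial(F\cup\infty)*\lk(F)$. Here $\infty$ is a new vertex. This boundary is the union of $\st(F)$ and the cone from $\infty$ over $\partial\st(F)$. Set $\omega(\infty)=0$, and consider the configuration
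\begin{equation}\label{eq:chart}
p(\omega)=\left(\frac{a}{1+\varepsilon\,\omega(a)}\right),\qquad a\in(\A\cap|\st F|)\cup\{\infty\}.
\end{equation}
Its cells are the equality sets of linear forms $\ell\le1+\varepsilon\omega$. For bounded $\omega$ and small $\varepsilon$, each lies in a facet of $Q$. They are therefore the cells of $(\partial Q)(\omega)$. This remains true, with the same $\varepsilon$, if points of $\A$ are moved slightly within their open simplices.

Suppose that at $\omega_0$ the carrier of every critical circuit contains $F$. Let $\Sigma_0$ be the set of maximal cells of $p(\omega_0)$ containing $\infty$. Let $T_0$ be the set of maximal cells of $K(\omega_0)$ outside $\st(F)$. All of these are affinely independent. Condition (G) holds, because a simplex containing $F$ meets one that does not inside $\partial\st(F)$. Near $\omega_0$ we have $T(p(\omega))=K(\omega)$ in rank zero.

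Changing a single height moves one point of~\eqref{eq:chart} radially. By Proposition~\ref{prop:local}, the composite of flips along any generic path near $\omega_0$ is therefore given by $\tau$. In particular it depends only on the endpoints.

\subsubsection{Heights of rank two}

\begin{proposition}\label{prop:flat}
The composite of flips along a generic path of heights depends only on its endpoints.
\end{proposition}

\begin{proof}
It suffices to treat a small loop around a height $\omega_0$ of rank two. Two cases are immediate.
\begin{enumerate}
\item[(a)] If no cell contains two critical circuits, their flips commute, by (S2) and Lemma~\ref{lem:indep}. The loop is then trivial.
\item[(b)] If the carriers of the critical circuits share a simplex of dimension at least one, the loop is trivial by the local model.
\end{enumerate}

Suppose now that some cell contains two critical circuits. Let $\Pi$ be the plane spanned by the critical dependences, and $C\subset\A$ its support. Any two distinct critical circuits have union $C$. A cell containing $C$ has no dependences outside $\Pi$, so it is an iterated pyramid over $C$. Hence $C$ is a cell.

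Add to $\A$ a new point $o$ in the relative interior of $\conv C$, at the height that puts it on the lifted cell. The resulting height has rank three. By (S1), the nearby subdivisions are described by a fan in $\R^3$. On a small sphere in this $\R^3$ there are finitely many points of rank two. Two of them, the poles, are obtained by raising or lowering $o$ alone.

At the upper pole $o$ is unused, and we see the loop that we want to study. At the lower pole no cell contains $C$, so we are in case (a). At any other point of rank two, the critical dependences span a plane different from $\Pi$. So at most one critical circuit omits $o$. The others have the same carrier as $C$, and the remaining one, if any, is carried by a face of it. We are in case (b).

The sphere minus the upper pole is simply connected, so the loop around that pole is trivial too.
\end{proof}

For $W$ regular over $K$, we obtain a morphism
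\[
\varphi(K,W)\colon K\to W
\]
by joining a height that defines $K$ to one that defines $W$. The heights defining a given triangulation form a convex set, so their choice is irrelevant. So is that of $\A$, since extra points can be kept unused along the whole path. The construction is compatible with isomorphisms. By~\eqref{eq:refine}, whenever $W$ is regular over $K_1$ and $K_1$ over $K$, we have
\begin{equation}\label{eq:trans}
\varphi(K,W)=\varphi(K_1,W)\,\varphi(K,K_1).
\end{equation}

\subsection{PL homeomorphisms}

Let $\PL_n$ be the groupoid of triangulations and PL homeomorphisms, with no isotopies imposed. Given $f\colon|K|\to|K'|$, choose $W$ regular over $K$ such that $f$ maps it isomorphically onto a triangulation regular over $K'$. Set
\[
\Phi(f)=\varphi(K',fW)^{-1}\circ f\circ\varphi(K,W).
\]
By Lemma~\ref{lem:cofinal} and~\eqref{eq:trans}, such a $W$ exists, its choice is irrelevant, and $\Phi\colon\PL_n\to\Pach_n$ is a functor. It sends each simplicial isomorphism to itself.

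\begin{definition}
Let $C\subset\R^n$ be a convex $n$-polytope and $e\colon C\to|K|$ a PL embedding. Let $f_s$ be a continuous path of homeomorphisms of $C$, fixed on $\partial C$ and linear on the simplices of one subdivision, with $f_0=\id$. The map $ef_1e^{-1}$, extended by the identity, is called a \emph{glide}. We write $N$ for the normal subgroupoid of $\PL_n$ formed by products of glides.
\end{definition}

We borrow the name from Epstein~\cite{Ep}, who uses it for a special case. By the PL disc theorem~\cite[Theorem 3.34]{RS}, every glide is conjugate to one for which $e$ is an affine map into the interior of a prescribed facet.

\begin{lemma}\label{lem:glide}
The functor $\Phi$ is trivial on $N$.
\end{lemma}

\begin{proof}
After conjugation, we have a path $f_s$ of homeomorphisms of $|K|$, linear on a subdivision $W_0$ and supported in the interior of a facet $\Delta$. We show that $\Phi(f_s)$ is locally constant.

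Fix $s_0$, and choose a subdivision $W$ of $f_{s_0}W_0$ that is regular over $K$. Let $\A$ be its vertex set. For $s$ near $s_0$, the map $g=f_sf_{s_0}^{-1}$ is linear on $W$. It moves only points of $\A$ interior to $\Delta$, and only slightly. We label $g\A$ by $\A$ and use the same heights for both.

Choose a generic path from $K$ to $W$ in two stages. In the first, the points interior to $\Delta$ are kept so high that they are unused, while the other heights move to generic final values. This stage gives the same flips for $\A$ and for $g\A$. In the second, only the interior heights move, so all critical circuits have carrier $\Delta$.

Around each flip of the second stage, choose a short interval on which the local model with $F=\Delta$ applies. If $g$ is close enough to the identity, then $\A$ and $g\A$ give the same labeled triangulations outside these intervals. Within each interval, the configurations~\eqref{eq:chart} for $\A$ and $g\A$ lie in the same ball $\U$. After making the path generic there for $g\A$, both composites are given by $\tau$. They agree because $\tau$ is locally constant.

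Hence $\varphi(K,gW)=g\circ\varphi(K,W)$, that is, $\Phi(g)=\id$.
\end{proof}

Conversely, let $m\colon T\to T'$ be a move $(A,B)$. The balls $A*\partial B$ and $\partial A*B$ are cones over their common boundary, from the barycenters of $A$ and of $B$. Identifying these cones, and using the identity elsewhere, defines a PL homeomorphism $h(m)\colon|T|\to|T'|$.

\subsection{Statement}

\begin{theorem}\label{th:PL}
The assignments $h$ and $\Phi$ induce mutually inverse isomorphisms between $\Pach_n$ and $\PL_n/N$.
\end{theorem}

\begin{proof}
Suppose that a move is realized by a circuit $D\subset\R^n$, so that both balls are identified with $\conv D$. Then $h(m)$ moves a cone point within the interior of $\conv D$. It therefore differs from the geometric identification by a glide. This shows that $h$ respects (R2) modulo $N$. It respects (R0) and (R1) exactly. So we have functors in both directions.

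We check that $\Phi(h(m))=m$. This is clear if $A$ or $B$ is a single vertex. Otherwise it says that $m$, followed by the flip $(B,x,\partial A)$, equals the flip $(A,x,\partial B)$. Realize $D$ as a circuit, and put $x$ at the Radon point. In the plane of heights there are then three rays: one for $x$, one for all of $A$, and one for all of $B$. Perturbing $x$ gives a polygon made of $m$ and one sweep of each flip, since every order of the facets of the boundary of a simplex is a line order. So the identity is an instance of (R2).

It remains to see that every PL homeomorphism is in the image of $h$ modulo $N$. By Lemma~\ref{lem:cofinal} and (S3), it is a composite of isomorphisms and of identity maps between subdivisions that differ by a flip. The two sides of such a flip have the same stellar subdivision at the Radon point. So it suffices to treat a stellar subdivision at a point $x$ interior to a simplex $A$ of dimension at least one.

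By Steinitz's theorem, realize $\st(A)$ as a regular triangulation of a convex polytope in $\R^n$, the free sum of $A$ and a realization of $\lk(A)$. Perturb the vertices into general position. The subdivided star is the cone from $x$ over the boundary, and a glide moves $x$ into general position. Now lower the height of $x$ from $+\infty$ to $-\infty$, with the other heights fixed and generic. This gives a sequence of geometric Pachner moves ending at the cone. They remove only simplices containing $A$ and create only simplices containing $x$, so they can be performed in the whole triangulation. By the first paragraph, $h$ sends their composite to the required map modulo $N$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Movie moves for smooth manifolds}\label{sec:smooth}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now identify $\PL_n/N$ with the groupoid $\Man_n$ of closed connected smooth $n$-manifolds and smooth isotopy classes of diffeomorphisms. Each smooth manifold is embedded in a Euclidean space, and $r$ denotes a smooth retraction of a neighborhood onto it.

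\subsection{Whitehead maps}

A \emph{Whitehead map} is a homeomorphism $t\colon|K|\to M$ that is a smooth immersion on each closed simplex of some subdivision. In a \emph{family} of Whitehead maps, this subdivision does not depend on the parameter, and the maps on each simplex depend smoothly on it. Two Whitehead maps are \emph{isotopic} if a one-parameter family joins them. This relation is preserved by composition with PL homeomorphisms of the source and diffeomorphisms of the target.

\begin{remark}
The Alexander isotopy is not a family in this sense, since its subdivision degenerates at the final time.
\end{remark}

A deformation of a Whitehead map that remains an immersion on each facet consists of Whitehead maps. Indeed, on the orientation covers such a map is finite-to-one and has positive local degree at every point, while its total degree is one. For the same reason the derivative $dt_x$, which is linear on each cone of the star of $x$, is a homeomorphism onto $T_{t(x)}M$.

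We use the following classical results.
\begin{enumerate}
\item[(W1)] Every closed smooth manifold is the target of a Whitehead map~\cite{Wh}. For $n\le4$, every triangulation is the source of one~\cite{Ca,HM}.
\item[(W2)] A compact family of piecewise smooth maps to a Euclidean space is uniformly $C^1$-approximated by its linear interpolations on suitable, arbitrarily fine subdivisions~\cite[\S9]{Mu}.
\item[(W3)] Two Whitehead maps $t_1,t_2$ with the same target are arbitrarily $C^1$-close to Whitehead maps $t_1',t_2'$ such that $(t_2')^{-1}t_1'$ is PL~\cite{Wh},~\cite[\S10]{Mu}.
\item[(W4)] The inclusions $O(3)\subset\Diff(S^2)$ and $O(4)\subset\Diff(S^3)$ are homotopy equivalences~\cite{Sm,Hat}.
\end{enumerate}
Here $C^1$-closeness is measured on the simplices of a common subdivision. A close enough approximation to a Whitehead map is isotopic to it, by the straight line followed by $r$.

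\subsection{Neighborhood of a simplex}

For a triangulated PL $(c-1)$-sphere $L$, let $E(L)$ be the space of homeomorphisms from the infinite cone over $L$ to $\R^c$ that are linear on the cone over each simplex. Set
\[
R(L)=GL_c(\R)\backslash E(L).
\]
Normalizing the maps on one facet identifies $R(L)$ with an open subset of a vector space. A subdivision $L'$ gives an inclusion $R(L)\subset R(L')$.

For $c\le2$ the space $R(L)$ is contractible. For $c=1$ it is a half-line. For $c=2$, the angles between consecutive rays and the lengths range over a convex set, so an orbit of $O(2)$ is a deformation retract of $E(L)$.

Fix a Whitehead map $t\colon|K|\to M$ and a family $u_\lambda\colon|K|\to M'$, with $\lambda$ in a compact manifold $\Lambda$. Subdivide $K$ so that all these maps are smooth on its simplices. Put $g_\lambda=u_\lambda t^{-1}$. We say that the family is \emph{good} near a subset of $\Lambda\times|K|$ if $g$ is smooth near the corresponding subset of $\Lambda\times M$.

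Let $\sigma$ be a simplex of codimension $c\ge1$, with link $L$. The derivatives of $u_\lambda$ and of $t$, taken modulo the directions tangent to $\sigma$, define two maps
\[
\nu_u,\ \nu_t\colon\Lambda\times\operatorname{int}\sigma\to R(L).
\]
They agree wherever the family is good.

\begin{lemma}\label{lem:step}
Let $X\subset\Lambda\times|K|$ be closed and $Z\subset\operatorname{int}\sigma$ compact. Suppose that the family is good near $X$. Suppose also that, near $\Lambda\times Z$, the maps $\nu_u$ and $\nu_t$ are joined by a homotopy that is stationary near $X$. Then the family can be deformed so as to become good near $\Lambda\times Z$. The deformation is supported arbitrarily close to $\Lambda\times Z$, is stationary near $X$, and does not subdivide $K$.
\end{lemma}

\begin{proof}
We drop $\lambda$ from the notation. Choose a facet $\Delta\supset\sigma$. Near $t(Z)$, extend $g|_{t(\Delta)}$ to a smooth map $\hat g$. Using a partition of unity and $r$, arrange that $\hat g=g$ near $X$. Put $\hat u=\hat g t$.

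Write points near $Z$ as $(y,z)$, with $y\in\sigma$ and $z$ in the cone over $L$, and let $|z|$ be the sum of the cone coordinates. Along $\sigma$, the derivatives $J_0=du$ and $J_1=d\hat u$ are conewise linear homeomorphisms that agree on the cone of $\Delta$. The space of all such homeomorphisms is the product of $R(L)$ with a vector space, which records the components tangent to $\sigma$. The classes of $J_0$ and $J_1$ are $\nu_u$ and $\nu_t$. So they are joined by a smooth path $J_s(y)$, stationary near $X$. Define
\[
v_s=r\Big((1-s)u+s\hat u+\big(J_s-(1-s)J_0-sJ_1\big)z\Big).
\]
Then $v_0=u$ and $v_1=\hat u$, while $v_s=u$ on $\sigma$ and near $X$. The derivative of $v_s$ along $\sigma$ is $J_s$. So $v_s$ is an immersion on each facet in a fixed neighborhood of $Z$.

We finish with a logarithmic cutoff, as in~\cite{BH}. Let $\beta(y)$ be a bump function equal to $1$ near $Z$. Let $\chi\colon[0,\infty)\to[0,1]$ be equal to $1$ near $0$, vanish beyond $\varepsilon$, and satisfy $|\chi'(\rho)|\le\varepsilon/\rho$. Consider
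\[
(y,z)\longmapsto v_{s\beta(y)\chi(|z|)}(y,z).
\]
Since $\partial_sv_s=O(|z|)$, differentiating the index contributes only $O(\varepsilon)$. For small $\varepsilon$ these maps are immersions on each facet. Extended by $u$, they give the required deformation.
\end{proof}

\subsection{Smoothing families}

\begin{proposition}\label{prop:smooth}
Let $2\le n\le4$.
\begin{enumerate}
\item[$(\mathrm{A}_n)$] For a triangulated PL $(n-1)$-sphere $L$, every map $S^k\to R(L)$ becomes null-homotopic in $R(L')$, for some subdivision $L'$.
\item[$(\mathrm{B}_n)$] In dimension $n$, a family $u_\lambda$ that is good near $\partial\Lambda\times|K|$ can be deformed, relative to $\partial\Lambda$, until all the $u_\lambda t^{-1}$ are diffeomorphisms.
\end{enumerate}
\end{proposition}

\begin{proof}
We know $(\mathrm{A}_2)$, and argue by induction.

\emph{$(\mathrm{B}_{n-1})$ implies $(\mathrm{A}_n)$.} Represent the map by a smooth family $e_\lambda\in E(L)$, and let $e_*$ be one member. The maps $e_\lambda/|e_\lambda|\colon|L|\to S^{n-1}$ are Whitehead maps. By $(\mathrm{B}_{n-1})$ and (W4), they deform to $a_\lambda e_*/|e_*|$ with $a_\lambda\in O(n)$. Interpolating the norms, we get a homotopy of piecewise smooth maps $|L|\to\R^n\setminus0$ from $e_\lambda$ to $a_\lambda e_*$, whose radial projections are Whitehead maps.

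Apply (W2). The ends are linear, so they do not change. The radial projections remain immersions on each facet, hence homeomorphisms. We obtain a homotopy in $E(L')$ that ends in a single orbit, as required.

We may take $L'$ to be an iterated stellar subdivision. Indeed, as in Lemma~\ref{lem:cofinal}, any subdivision is refined by cutting along finitely many hyperplanes. Each cut is achieved by stellar subdivisions of the edges crossing the hyperplane.

\emph{$(\mathrm{A}_c)$ for $c\le n$ implies $(\mathrm{B}_n)$.} Suppose that the family is good near the $(j-1)$-skeleton of $K$, and put $c=n-j$. We will make it good near the $j$-skeleton of a subdivision. In each use of Lemma~\ref{lem:step}, the set $X$ consists of $\partial\Lambda\times|K|$ and the sets already treated. If $c\le2$, the spaces $R(L)$ are contractible, and we simply apply the lemma to each $j$-simplex.

Let $c\ge3$, and take the $j$-simplices $\sigma$ of $K$ one after another. The maps $\nu_u$ and $\nu_t$ agree near the boundary of $\Lambda\times\sigma$. Applying $(\mathrm{A}_c)$ cell by cell, they become homotopic relative to a neighborhood of this boundary after finitely many stellar subdivisions of the link. A stellar subdivision of the link at $\rho$ is induced by one of the ambient complex at $\sigma\cup\rho$, a simplex of dimension at least $j+2$. This only refines the normal cones of the other $j$-simplices, so earlier homotopies persist. Call the final complex $K'$.

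Let $Y$ be the union of the closed simplices of $K'$ of dimension at most $j$ that are not in $K$. Outside the $(j-1)$-skeleton of $K$, it lies in open simplices of $K$ of codimension at most $c-2\le2$. Working in $K$, apply Lemma~\ref{lem:step} to its intersections with the simplices of codimension two, and then of codimension one. This needs no subdivision, and changes nothing near the $j$-skeleton of $K$. The family is now good near $Y$. Working in $K'$, apply the lemma to the $j$-simplices of $K$. The family is then good near the whole $j$-skeleton of $K'$.

After the step $j=n-1$, each $u_\lambda t^{-1}$ is a smooth homeomorphism with invertible derivative.
\end{proof}

\subsection{Small homeomorphisms}

Say that $u'$ is \emph{$\delta$-close} to a Whitehead map $u$ if, on a common subdivision,
\[
|u'-u|\le\delta\qquad\text{and}\qquad|du'(\xi)-du(\xi)|\le\delta\,|du(\xi)|
\]
for all tangent vectors $\xi$. This is unaffected by precomposing both maps with a PL homeomorphism.

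\begin{lemma}\label{lem:small}
For each Whitehead map $t\colon|K|\to M$ there is $\delta>0$ such that every PL homeomorphism $f$ of $|K|$ for which $tf$ is $\delta$-close to $t$ lies in $N$.
\end{lemma}

\begin{proof}
Let $\eta>0$ be small. Near each point $x$, the map $\psi=dt_x$ is a PL chart, and $|d\psi(\xi)-dt(\xi)|\le\eta|dt(\xi)|$ on a small enough neighborhood. Cover $|K|$ by $n+1$ finite families of compact sets, pairwise disjoint within each family. Take them so small that each lies in the interior of a convex polytope in one of these charts. For each set choose a bump function $\chi$, smooth in the chart, equal to $1$ near the set and supported in the interior of the polytope. Within a family, take the supports disjoint. Finally choose $\delta\le\eta$, very small compared with these data.

Below, the constants in $O(\eta)$ depend only on $n$. In each chart, the derivative of $f$ is within $O(\eta)$ of the identity. Since $f-\id$ is tiny, the same holds for $\id+\chi\cdot(f-\id)$. Let $g$ be a linear interpolation of this map, given by (W2), on a fine subdivision on which $f$ is linear. Then $g-\id$ has Lipschitz constant $O(\eta)<1$. So the straight line from $\id$ to $g$ consists of homeomorphisms, and $g$ is a glide. It equals $f$ near the chosen set. If $f$ is the identity near some compact set, we can arrange that $g$ is too.

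Compose $f$ on the left with the inverses of the glides obtained from the first family. The result is the identity near the sets of that family. It satisfies the same estimates, with larger constants. Repeating this $n+1$ times leaves the identity, provided $\eta$ and then $\delta$ were small enough.
\end{proof}

\subsection{Main statement}

By (W1), choose a Whitehead map $t_K\colon|K|\to M_K$ for each triangulation $K$. Let $f\colon|K|\to|K'|$ be a PL homeomorphism. By $(\mathrm{B}_n)$ with $\Lambda$ a point, there is a diffeomorphism $g\colon M_K\to M_{K'}$ such that $gt_K$ is isotopic to $t_{K'}f$. By $(\mathrm{B}_n)$ with $\Lambda$ an interval, $g$ is unique up to smooth isotopy. We thus have a functor
\[
\Psi\colon\PL_n\to\Man_n,\qquad \Psi(f)=[g].
\]

\begin{theorem}\label{th:main}
For $n=2,3,4$, the assignment $m\mapsto\Psi(h(m))$ defines an equivalence of groupoids
\[
\Pach_n\xrightarrow{\ \simeq\ }\Man_n.
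\]
In other words, every diffeomorphism between closed connected smooth $n$-manifolds is represented, up to isotopy, by a sequence of Pachner moves and relabelings. Two sequences with the same ends represent smoothly isotopic diffeomorphisms if and only if they are related by the formal relations {\rm(R0)}, by commutation, and by the polygons of Section~\ref{sec:reg}. These are three pentagons for $n=2$, four hexagons for $n=3$, and eight heptagons for $n=4$.
\end{theorem}

\begin{proof}
By Theorem~\ref{th:PL}, it suffices to show that $\Psi$ induces an equivalence $\PL_n/N\to\Man_n$.

A glide is conjugate to the end of a simplexwise linear path $f_s$ supported in a simplex on which $t_K$ is smooth. Simplexwise linear homeomorphisms form an open set in the space of vertex positions, so we may take the path smooth in $s$. Then $t_Kf_s$ is an isotopy. Hence $\Psi$ is trivial on $N$.

Every smooth $M$ admits a Whitehead map from some $K$, and $M\cong M_K$ by $(\mathrm{B}_n)$. So $\Psi$ is essentially surjective.

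Given a diffeomorphism $g\colon M_K\to M_{K'}$, apply (W3) to $gt_K$ and $t_{K'}$. We get a PL homeomorphism $f$ with $t_{K'}f$ isotopic to $gt_K$. So $\Psi$ is full.

Finally, let $f$ be a PL homeomorphism of $|K|$ with $\Psi(f)=\id$. There is an isotopy $u_s$ from $t=t_K$ to $tf$. Let $\delta$ be given by Lemma~\ref{lem:small}, and take $\delta'$ much smaller. Choose $0=s_0<\dots<s_k=1$ so that consecutive maps $u_{s_i}$ are $\delta'$-close. By (W3), there are PL homeomorphisms $f_i$ with $tf_i$ $\delta'$-close to $u_{s_i}$. We may take $f_0=\id$ and $f_k=f$. Then $tf_{i+1}f_i^{-1}$ is $\delta$-close to $t$, so $f_{i+1}f_i^{-1}\in N$. Hence $f\in N$.
\end{proof}

\begin{corollary}
Let $M$ be a closed connected smooth $4$-manifold, with a Whitehead triangulation $K$. Then $\pi_0\Diff(M)$ is the group of sequences of Pachner moves and relabelings from $K$ to itself, modulo {\rm(R0)}, commutation and the eight heptagons. In particular, every orientation-preserving diffeomorphism of $S^4$ is smoothly isotopic to the identity if and only if this group has order two for $K=\partial\Delta^5$.
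\end{corollary}

\begin{corollary}
For $n=2,3,4$, assign an object of some category to each triangulation, and an isomorphism to each move and each relabeling. This defines a functor on $\Man_n$, through the equivalence above, if and only if {\rm(R0)}, {\rm(R1)} and {\rm(R2)} hold. Up to isomorphism, every functor on $\Man_n$ arises in this way.
\end{corollary}

\begin{remark}
The bound $n\le4$ is used in both halves of the proof. In Section~\ref{sec:moves} it puts the links of edges within the range of Steinitz's theorem. In Section~\ref{sec:smooth} it puts the links of vertices within the range of (W4). We make no claim for $n\ge5$.
\end{remark}

\end{document}
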